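\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\LCH}{\mathrm{LCH}}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\hmu}{\widehat\mu}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\textup{(\theenumi)}}
\title[The contact Conley conjecture and Reeb orbits]{The contact Conley
conjecture and closed Reeb orbits on prequantization bundles}
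\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $(M^{2n+1},\xi)\to(B,\omega)$ be a prequantization circle bundle with
$c_1(\xi)|_{\pi_2(M)}=0$. We prove that every supporting contact form,
degenerate or not, has infinitely many simple closed Reeb orbits if
$c_1(TB)|_{\pi_2(B)}=0$, or if $B$ is negative monotone and either has minimal
Chern number at least $n-2$ or is a complete intersection with its hyperplane
class. No assumption is made on Betti numbers or on the indices of the orbits.
For the proof we show that a symplectically degenerate maximum, simple or
iterated, forces infinitely many closed Reeb orbits on any closed contact
manifold of dimension at least three. For positive monotone $B$, we remove the
condition on Betti numbers from Xie's computation of linearized contact
homology and from his multiplicity bounds.
\end{abstract}
\maketitle
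\tableofcontents

\section{Introduction}

\subsection{Background}

This paper concerns the number of closed Reeb orbits on a prequantization
bundle and its dependence on the sign of the first Chern class of the base.

Let $(B^{2n},\omega)$, $n\ge1$, be closed, connected and symplectic, with
$[\omega]$ integral. Let $\pi:M\to B$ be a circle bundle with Euler class
$-[\omega]$, and let $\beta$ be a connection form with $d\beta=\pi^*\omega$
whose fibers have period one. We put $\xi=\ker\beta$. We write $b_j(B)$ for the
rational Betti numbers of $B$, $b(B)$ for their sum, and $\chi(B)$ for the Euler
characteristic. It is conjectured that every contact form $\alpha$ with kernel
$\xi$ has at least $b(B)$ simple closed Reeb orbits
\cite[Conjecture~1.1]{Liu26}. Partial results in higher dimensions usually
require nondegeneracy and restrictions on Conley--Zehnder indices; see
\cite{GGM18,AbM26,Liu26,Xie26}.

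Hamiltonian dynamics suggests that much more is true for most bases. If
$c_1(TB)|_{\pi_2(B)}=0$, or if $B$ is negative monotone, then every Hamiltonian
diffeomorphism of $B$ has infinitely many periodic points
\cite{SZ92,Hin09,Gin10,GG09,Hei12,GG12,CGG13}. The analogous assertion for Reeb
flows on $M$ is called the \emph{contact Conley conjecture}. Ginzburg, G\"urel,
and Macarini proved it when $B$ is aspherical and $c_1(\xi)$ is atoroidal
\cite{GGM15}, \cite[Theorem~6.4]{GGM18}. Ginzburg and Shon \cite{GS18} treated
nondegenerate forms over symplectically aspherical bases with torsion-free
fundamental group.

The work closest to ours is that of Xie \cite{Xie26}. Like him, we assume
throughout that
\[
 c_1(\xi)|_{\pi_2(M)}=0 .
\]
Then $c_1(TB)=\kappa[\omega]$ on $\pi_2(B)$ for some $\kappa\in\R$
\cite[Lemma~3.1]{Xie26}. Let $c_B$ be the nonnegative generator of
$c_1(TB)(\pi_2(B))$, and take $\kappa=0$ when $c_B=0$. For
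$\omega|_{\pi_2(B)}\ne0$, Xie computes the contractible linearized contact
homology of $M$ under the condition
\begin{equation}\label{eq:betti}
 b_j(B)\,b_{j+2\operatorname{sign}(\kappa)c_B-1}(B)=0\qquad(j\in\Z);
\end{equation}
see \cite[Theorem~1.1]{Xie26}. For $\kappa\ne0$ he deduces finite lower bounds
on the number of orbits of a nondegenerate form, assuming \eqref{eq:betti} and
two index conditions \cite[Theorems~1.5 and~1.8]{Xie26}. For $c_B=0$ he finds
infinitely many orbits if $\alpha$ is nondegenerate and either
$H_{\mathrm{odd}}(B;\Q)=0$ or $\omega|_{\pi_2(B)}=0$
\cite[Theorem~1.11]{Xie26}.

The difficulty with degenerate forms comes from \emph{symplectically degenerate
maxima}. On suitably fillable contact manifolds, a simple orbit of this kind
forces infinitely many closed orbits \cite{GHHM13}. Fernandes and Pering
\cite{FP26} extended this to iterated orbits that are non-torsion in the first
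homology of a Liouville filling, and they record the case of a general iterated
orbit as a conjecture. When $\omega|_{\pi_2(B)}\ne0$ the fiber of $M$ is torsion,
so it is the general case that is needed here.

\subsection{Main results}

Let $r_\alpha$ be the number of geometrically distinct contractible closed Reeb
orbits of $\alpha$.

\begin{theorem}\label{thm:main}
Assume one of the following.
\begin{enumerate}
\item $c_B=0$.
\item $\kappa<0$, and some $\omega$-compatible almost complex structure on $B$
has no nonconstant holomorphic spheres. This is the case whenever $\kappa<0$ and
$c_B\ge n-2$.
\item $\kappa<0$, $B$ is a smooth complete intersection in a projective space,
and $\omega$ is the Fubini--Study form in the hyperplane class.
\end{enumerate}
Then every contact form $\alpha$ supporting $\xi$, possibly degenerate, has
infinitely many geometrically distinct simple closed Reeb orbits whose
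projections have finite order in $\pi_1(B)$. If $\omega|_{\pi_2(B)}\ne0$, then
$r_\alpha=\infty$.
\end{theorem}

\begin{remark}
In cases (ii) and (iii), the theorem replaces the finite bounds of
\cite[Theorem~1.5]{Xie26} by $r_\alpha=\infty$. It also drops \eqref{eq:betti},
nondegeneracy, and both index conditions. Case (ii) contains the negative
monotone range $c_B\ge n$ of \cite[Theorem~6.2]{GGM18}. Case (i) removes
nondegeneracy and the condition on odd homology from
\cite[Theorem~1.11]{Xie26}. For example, it applies to all contact forms over a
K3 surface or a quintic threefold. To our knowledge, the contact Conley
conjecture was not previously known for all supporting forms over any base with
$\omega|_{\pi_2(B)}\ne0$.
\end{remark}

\begin{remark}\label{rem:scope}
If $\dim M\le7$, the theorem covers every base with $\kappa\le0$. In these
dimensions a Reeb flow with finitely many closed orbits can therefore exist only
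over a positive monotone base. For $n\ge4$ we obtain nothing new about negative
monotone bases outside (ii) and (iii). For them multiply covered spheres
obstruct our construction of a graded product. The augmented Floer theories of
\cite{ALZ26} may be relevant to that case, which we do not pursue.
\end{remark}

An isolated closed Reeb orbit $\gamma$ on a contact manifold of dimension $2n+1$
has local Floer homology groups $\HF_*(\gamma)$ over $\Z_2$. They vanish above
degree $\hmu(\gamma)+n+1$, where $\hmu$ is the mean index (see
Section~\ref{subsec:local}). We call $\gamma$ a \emph{symplectically degenerate
maximum} (SDM) if $\HF_{\hmu(\gamma)+n+1}(\gamma)\ne0$; cf.\
\cite{GHHM13,FP26}. The next result is not restricted to prequantization
bundles.

\begin{theorem}\label{thm:sdm}
Let $\alpha$ be a contact form on a closed manifold of dimension at least three,
and let $\gamma$ be an SDM of period $A$, not necessarily simple. For every
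$\delta>0$ and all sufficiently large $k$, there is a closed Reeb orbit freely
homotopic to $\gamma^k$ with period in $(kA,kA+\delta)$. Consequently,
infinitely many simple closed orbits have an iterate freely homotopic to an
iterate of $\gamma$.
\end{theorem}

\begin{remark}
This proves the conjecture on iterated maxima recorded in \cite{FP26}. No
filling is needed, and there is no condition on $c_1(\xi)$ or on the homotopy
class of $\gamma$.
\end{remark}

For $\kappa>0$ there are flows with finitely many closed orbits, such as those
on irrational ellipsoids. In this case we show that \eqref{eq:betti} is
unnecessary. As in \cite{Xie26}, $\LCH^0$ denotes the linearized homology, in
Conley--Zehnder grading, of the contractible quotient of Pardon's contact
algebra \cite{Par19}.

\begin{theorem}\label{thm:positive}
Assume that $\kappa>0$, and let $\alpha$ be a nondegenerate contact form
supporting $\xi$.
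\begin{enumerate}
\item There is a graded augmentation $\varepsilon_\alpha$ such that
\begin{equation}\label{eq:lch}
 \LCH^0_k(M,\alpha;\varepsilon_\alpha)\cong
 \bigoplus_{m\ge1}H_{k-2mc_B+n}(B;\Q)\qquad(k\in\Z).
\end{equation}
\item Theorems~1.5 and~1.8 of \cite{Xie26} hold without \eqref{eq:betti}. In
particular, let $n\ge2$, let $p\ge0$ satisfy $p\not\equiv n\pmod 2$, and suppose
that all good contractible orbits have $\hmu\ne0$ and Conley--Zehnder index
$\mu\ne\pm p$. Then
\[
 r_\alpha\ge
 \begin{cases}\chi(B)+2b_n(B),&p=0,\\ \chi(B)+4b_{n-p}(B),&p>0.\end{cases}
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Cubic and quartic threefolds violate \eqref{eq:betti}. For them, part (ii) with
$p=0$ gives the conjectured bounds $b(B)=14$ and $b(B)=64$. Formula
\eqref{eq:lch} is the one expected from \cite{EGH00,Bou02}, and Ishikawa
\cite[Section~11]{Ish18} proves the corresponding vanishing of the differential
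in his Kuranishi version of symplectic field theory. Related computations in
Floer theory appear in \cite{DL19,BKK24}. What part (i) adds is a proof in
Pardon's framework, where the counting argument of \cite{Xie26} can be applied.
\end{remark}

\subsection{Outline of the proofs}

Theorem~\ref{thm:sdm} is proved in Section~\ref{sec:sdm}. We squeeze the
Hamiltonian between two model functions, following Ginzburg's Floer-theoretic
version \cite{Gin10} of Hingston's argument \cite{Hin09}, and we split the Floer
complex along a shell as in Hein \cite{Hei12}. The new point is that the models
are not contact forms. They are time-dependent Hamiltonians on the
symplectization, defined in a chart that moves with the orbit. Such a chart is
embedded even when the orbit is multiply covered.

In Section~\ref{sec:sh} we define symplectic homology in the symplectization of
$M$, controlling the negative end inside the associated line bundle. This bundle
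has been used for related purposes in \cite{AGH18,GS18,AlK23}. In case (i) the
homology has infinite rank in degree $n+1$. In case (ii), and for a Liouville
filling in case (iii), it contains a non-nilpotent class of degree less than
$n+1$. Section~\ref{sec:lch} proves \eqref{eq:lch} by showing that the moduli
spaces which could spoil it are empty. In Section~\ref{sec:mult} we count
orbits, using an index argument of Salamon and Zehnder \cite{SZ92} when $c_B=0$
and a subadditivity argument modeled on \cite{GG12,CGG13} when $\kappa<0$.
Theorems~\ref{thm:main} and~\ref{thm:sdm} use no virtual techniques.

\section{Preliminaries}

\subsection{Conventions for Floer homology}

All Floer groups have coefficients in $\Z_2$. On an exact symplectic manifold
$(V^{2n+2},d\lambda)$ we set
\[
 \iota_{X_H}d\lambda=-dH,\qquad \A_H(x)=\int x^*\lambda-\int H_t(x(t))\,dt,
\]
and denote the flow of $X_H$ by $\varphi_H^t$. A solution of
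$\partial_su+J(\partial_tu-X_{H_s})=0$ has its input at $s=+\infty$ and its
output at $s=-\infty$, and satisfies
\begin{equation}\label{eq:energy}
 \frac{d}{ds}\A_{H_s}(u(s,\cdot))=\int|\partial_su|^2dt-\int(\partial_sH_s)(u)\,dt .
\end{equation}
A small nondegenerate minimum of $H$ has Conley--Zehnder index $\mu=n+1$. The
differential lowers the action and has degree $-1$. The pair-of-pants product
has degree $-n-1$.

We write $\HF^I(H)$ for Floer homology in an action interval $I$, whose endpoints
are always chosen outside the relevant action spectra. For degenerate $H$ it is
defined by a small perturbation. If $H\le H'$, a monotone homotopy
($\partial_sH_s\le0$) gives a map $\HF^I(H)\to\HF^I(H')$, which commutes with the
maps that raise the endpoints of $I$.

We need the following standard form of the energy--capacity inequality; cf.\
\cite{GS18}.

\begin{lemma}\label{lem:displace}
Let $G$ and $D$ be compactly supported Hamiltonians on $T^*S^1\times\C^n$.
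Suppose that $0\le D\le e$ and that $\varphi_D^1$ displaces the support of $G$.
If $\inf I>0$, then $\HF^I(G)\to\HF^{I+2e}(G)$ is zero on contractible orbits.
\end{lemma}

\begin{proof}
The map $\HF^I(D)\to\HF^{I+e}(D)$ factors through the Floer homology in $I$ of
the constant function $e$, so it is zero. Let $D_\tau$ generate
$\varphi_{\tau G}^t\circ\varphi_D^t$. By displacement, the fixed points and
actions of $D_\tau$ do not depend on $\tau\in[0,1]$. Hence
$\HF^I(D_1)\to\HF^{I+e}(D_1)$ is zero as well. Since $G\le D_1\le G+e$, the map
in the lemma factors through this one.
\end{proof}

\subsection{Local Floer homology}\label{subsec:local}

Let $\Gamma$ be a compact connected isolated set of fixed points of
$\varphi_H^1$ on which the action is constant. Its local Floer homology
$\HF_*(H,\Gamma)$ has the following properties; see \cite[Section~3]{Gin10},
\cite{GG10}, and, for sets of fixed points, \cite{McL12}.
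\begin{itemize}
\item[(L1)] It is invariant under deformations of $H$ during which $\Gamma$ is
the entire fixed point set in one fixed neighborhood. Composing the flow with a
loop of local Hamiltonian maps shifts the degree and the mean index by the same
amount.
\item[(L2)] If $H$ is autonomous and $C^2$-small near $\Gamma$, then
$\HF_{n+1-j}(H,\Gamma)$ is the local Morse cohomology of $(H,\Gamma)$ in degree
$j$.
\end{itemize}

For a contact form $\alpha$ on a closed manifold $M^{2n+1}$, let
$W=(0,\infty)\times M$ with $\lambda=\rho\alpha$. The set $\Spec(\alpha)$ of
periods is closed and has measure zero. Let $\gamma$ be an isolated closed orbit
of period $A$. If $H=h(\rho)$ with $h'(1)=A$ and $h''(1)>0$, then the embedded
circle $\Gamma=\{1\}\times\operatorname{im}\gamma$ is an isolated set of fixed
points of $\varphi_H^1$, of mean index $\hmu(\gamma)$. We put
$\HF_*(\gamma)=\HF_*(H,\Gamma)$. The index estimates of \cite{SZ92} (see also
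\cite{GG10}) give:
\begin{itemize}
\item[(L3)] If $\HF_j(\gamma)\ne0$, then $|j-\hmu(\gamma)|\le n+1$. Equality is
possible only if $d\varphi_H^1$ is unipotent along $\Gamma$.
\end{itemize}
The difference $j-\hmu(\gamma)$ does not depend on the trivialization, so neither
does the definition of an SDM.

\section{Symplectically degenerate maxima}\label{sec:sdm}

In this section $(M^{2n+1},\alpha)$, $n\ge1$, is any closed contact manifold, and
$\gamma$ is an SDM of period $A$. We take $H=h(\rho)$ as above, with $h$ convex,
zero for $\rho\le\frac12$, and linear at infinity. The slope at infinity is
chosen so that none of its integer multiples lies in $\Spec(\alpha)$. The action
of $\Gamma$ is $c=A-h(1)>0$.

\subsection{A moving chart}

By the isotropic neighborhood theorem, we may identify a neighborhood of $\Gamma$
with a neighborhood of $S^1\times\{0\}$ in $V=T^*S^1\times\C^n$. Let
$(\theta,\varrho,z)$ be the coordinates on $V$, and set
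\[
 R=\varrho^2+\pi|z|^2 .
\]
Fix a smooth nondecreasing function $\chi:[0,1]\to[0,1]$ equal to $0$ near $0$
and to $1$ near $1$.

\begin{lemma}\label{lem:chart}
There are a neighborhood $U$ of $\Gamma$, a smooth family $F_s:U\to\R$,
$s\in[0,1]$, and a smooth loop of symplectic embeddings
$\Theta_t:U\to\{\rho>\frac12\}$, $t\in\R/\Z$, with the following properties,
where $K_t=\chi'(t)F_{\chi(t)}$.
\begin{enumerate}
\item Each $F_s$ vanishes on $\Gamma$ and is positive on $U\setminus\Gamma$.
\item The loop $\Theta_t$ is generated by $H-K_t\circ\Theta_t^{-1}$, and
$\Theta_t=\varphi_H^t$ on $\Gamma$.
\item The points of $\Gamma$, as constant orbits of $K$, have mean index zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\psi=\varphi_H^1$ fixes $\Gamma$ pointwise, and $d\psi$ is unipotent
there by (L3). Hence $x\mapsto w=(x+\psi(x))/2$ is a diffeomorphism near
$\Gamma$. Since $\psi$ is symplectic, $\psi(x)-x$ is a symplectic vector field in
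the variable $w$. It vanishes on $\Gamma$, so it equals $X_F(w)$ for a function
$F$ with $F|_\Gamma=0$. The critical set of $F$ is $\Gamma$, because $\gamma$ is
isolated. Along $\Gamma$ the derivative $DX_F$ is nilpotent. Therefore
\[
 \psi_s\bigl(w-\tfrac s2X_F(w)\bigr)=w+\tfrac s2X_F(w),\qquad s\in[0,1],
\]
defines a symplectic isotopy from the identity to $\psi$ on one neighborhood of
$\Gamma$. For $s>0$ the fixed point set of $\psi_s$ is $\Gamma$, and $d\psi_s$ is
unipotent along $\Gamma$.

Define $F_s$ by $F_s(w+\frac s2X_F(w))=F(w)$. At the point $w+\frac s2X_F(w)$,
both the velocity field of $\psi_s$ and $X_{F_s}$ are equal to
$(1-\frac s2DX_F(w))^{-1}X_F(w)$. Thus $F_s$ generates $\psi_s$. On a small $U$,
put
\[
 \Theta_t=\varphi_H^t\circ\psi_{\chi(t)}^{-1}.
\]
This equals $\varphi_H^t$ near $t=0$ and $\varphi_H^{t-1}$ near $t=1$, so it is a
smooth loop. Properties (ii) and (iii) follow.

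For (i) we argue as in \cite[Section~3]{Gin10}. By (L1), (iii), and the
definition of an SDM, the isotopy $(\psi_{st})_{t\in[0,1]}$ has nonzero local
homology in degree $n+1$ for every $s\in(0,1]$. It is generated by $sF_{st}$. The
formula for $X_{F_s}$ gives the pointwise bound $|X_{F_{st}}-X_F|\le Cs|X_F|$.
Hence a trajectory of any convex combination of $sF_{st}$ and $sF$ satisfies
\[
 x(1)-x(0)=sX_F(x(0))+O(s^2)\,|X_F(x(0))| .
\]
For small $s$ it is closed only if $x(0)\in\Gamma$. By (L1) and (L2), the local
Morse cohomology of $(F,\Gamma)$ is nonzero in degree zero. An isolating block
for $-\nabla F$ then has a component with empty exit set. All trajectories in
this component converge to $\Gamma$, so the component is a neighborhood of
$\Gamma$ on which $F>0$ off $\Gamma$. Shrinking $U$ gives (i).
\end{proof}

For a one-periodic Hamiltonian $P$ on $U$ that equals $K$ outside a compact set,
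define a Hamiltonian on $W$ by
\[
 H^P_t=H+(P_t-K_t)\circ\Theta_t^{-1}.
\]
Then $H^K=H$, and $P\le P'$ implies $H^P\le H^{P'}$. By
Lemma~\ref{lem:chart}(ii), the substitution $u(s,t)=\Theta_t(v(s,t))$ turns
Floer's equation for $H^P$ into Floer's equation for $P$. For a contractible loop
$y:\R/k\Z\to U$ we have
\begin{equation}\label{eq:shift}
 \A_{H^P}(\Theta y)=kc+\A_P(y).
\end{equation}
Indeed, the two sides have the same differential and agree at constant loops in
$\Gamma$.

\subsection{Proof of Theorem~\ref{thm:sdm}}

All orbits below have period $k$. In $W$ we use only those freely homotopic to
$\gamma^k$, and in $V$ only contractible ones.

\textit{Step 1.} We fix an energy threshold. Choose $0<R_1<R_2<R_3$ with
$\{R\le R_3\}\subset U$, and let $\Sigma=\{R_1<R<R_2\}$. Fix a compatible
one-periodic $J_t$ on $W$ that is of contact type at infinity, is independent of
$t$ on $\{\rho\le\frac12\}$, and is the image under $\Theta_t$ of the standard
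structure on $\{R\le R_2\}$. By the monotonicity lemma there is $\hbar\in(0,1)$
with the following property. A nonconstant holomorphic curve has area greater
than $\hbar$ if it is proper in $\Sigma$ and meets $\{2R=R_1+R_2\}$, or if it is
proper in $\{\rho<\frac12\}$ and meets $\{\rho=\frac14\}$. The constant $\hbar$
is independent of $k$ and $\delta$. Perturbations for transversality are made
outside these two regions.

Orbits of $H^P$ with positive action lie in $\{\rho>\frac12\}$. A Floer cylinder
between them with energy less than $\hbar$ cannot reach $\{\rho=\frac14\}$. At
the other end of $W$ the maximum principle applies. Hence $\HF^I(H^P)$ and the
monotone continuation maps are defined whenever $\inf I>0$ and $I$ has length
less than $\hbar$.

\textit{Step 2.} We construct a Hamiltonian below $H$. Given $\delta$, choose
$e>0$ with $5e<\min\{\delta,\hbar,c\}$. Since $n\ge1$, there is
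$R_0\in(0,R_1/4)$ such that $\{R\le3R_0\}$ is displaced in $V$ by a compactly
supported Hamiltonian with values in $[0,e]$. Choose a smooth nondecreasing
function $l$ that is zero on $[0,R_0]$, positive and convex on $(R_0,2R_0]$, and
equal to a constant $\ell$ on $[3R_0,\infty)$. By Lemma~\ref{lem:chart}(i) we can
arrange that $\ell\le F_s$ on $\{R_0\le R\le R_3\}$ for all $s$. Put
\[
 L_t=\chi'(t)\,l(R)\qquad\text{on }V .
\]
There is a Hamiltonian $P^-\le K$ equal to $L$ for $R\le R_2$ and to $K$ for
$R\ge R_3$.

The constant orbits of $L$ in $\{R\le R_0\}$ have action zero. Its other constant
orbits have action at most $-k\,l(2R_0)$. A nonconstant contractible orbit has
$\varrho=0$ and $k\,l'(R)=j$ for an integer $j\ge1$. Its mean index is $2nj$ and
its action is $jR-k\,l(R)$. If $R\le2R_0$, convexity shows that this action is at
least $R_0$. If $R\ge2R_0$ and the action is at least $-1$, then
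$3jR_0\ge k\,l(2R_0)-1$. Thus for all sufficiently large $k$ we have:
\begin{itemize}
\item[$(*)$] $k\ell>1$, and every orbit of $L$ outside $\{R\le R_0\}$ with action
in $[-1,R_0)$ has mean index greater than $2n+3$.
\end{itemize}
Fix any such $k$. For $0<\eta<\min\{e,R_0\}$, put
\[
 I=(-\eta,\eta),\qquad I'=(-\eta,\eta+2e).
\]

\textit{Step 3.} We find a summand on which enlarging the interval gives zero.
Since $|\mu-\hmu|\le n+1$, condition $(*)$ implies that
$\HF_{n+1}^{I'-2e}(L)\to\HF_{n+1}^{I}(L)$ is an isomorphism. Apply
Lemma~\ref{lem:displace}, after rescaling time, to $L_t-\chi'(t)\ell$, whose
actions exceed those of $L$ by $k\ell$. It shows that
$\HF^{I'-2e}(L)\to\HF^{I'}(L)$ is zero. Therefore
\begin{equation}\label{eq:dies}
 \HF_{n+1}^{I}(L)\longrightarrow\HF_{n+1}^{I'}(L)\quad\text{is zero.}
\end{equation}

Every point of $\overline\Sigma$ is a constant orbit of $P^-$ with action
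$-k\ell<-1$. So an orbit of $H^{P^-}$ with action in $kc+I'$ either lies in
$\Theta_t(\{R<R_1\})$ for all $t$, or lies outside $\Theta_t(\{R\le R_2\})$ for
all $t$. In the moving chart, Floer cylinders are holomorphic over $\Sigma$. By
Step~1, a cylinder in this action interval with one end of the first kind stays
in $\Theta_t(\{R<R_2\})$. The same confinement holds for $L$ on $V$. Together
with \eqref{eq:shift}, this shows that $\HF^I(L)$ and $\HF^{I'}(L)$ are direct
summands of $\HF^{kc+I}(H^{P^-})$ and $\HF^{kc+I'}(H^{P^-})$, compatibly with
the maps induced by $I\subset I'$.

\textit{Step 4.} We show that, for small $\eta$, continuation to $\HF^{kc+I}(H)$
is nonzero on the summand $\HF_{n+1}^I(L)$. Let $Q\ge0$ be supported in
$\{R<R_1\}$ and equal to $R+1-\cos2\pi\theta$ on $\{R\le3R_0\}$. Let
$x_0\in\Gamma$ be the point $\theta=0$. For $\nu>0$ set $P^+=K+\nu Q$.

The point $x_0$ is a constant orbit of $P^+$ of action zero, and the Hessians of
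$P^+_t$ at $x_0$ are positive definite. The eigenvalues of its asymptotic
operator are strictly monotone in $\nu$, so $x_0$ is nondegenerate for all small
$\nu>0$. Positivity of the Hessians gives $\mu(x_0)\ge n+1$. By
Lemma~\ref{lem:chart}(iii), $\hmu(x_0)\to0$ as $\nu\to0$. Hence we can fix $\nu$
with $\mu(x_0)=n+1$. As $x_0$ is an isolated orbit, the nonconstant Floer
cylinders of $H^{P^+}$ asymptotic to $\Theta x_0$ have energy bounded below by a
positive constant, uniformly under small perturbations. Choose $2\eta$ below
this constant. Then $\Theta x_0$ spans a direct summand of the complex of
$H^{P^+}$ in $kc+I$.

To compute the homology of $H^{P^-}$, first perturb $P^-$ to
$P^-+\nu'\chi'Q\le P^+$, with $\nu'>0$ very small. Near $\{R\le R_0\}$ this
leaves two orbits, namely $x_0$ in degree $n+1$ and the point $\theta=\frac12$ of
$\Gamma$ in degree $n$. By (L2) their homology is $H^*(S^1)$. Together with
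$(*)$, this shows that $x_0$ represents a class in $\HF_{n+1}^I(L)$.

Consider a monotone homotopy from this perturbation to $P^+$. By
\eqref{eq:energy}, a continuation cylinder from $\Theta x_0$ to $\Theta x_0$ has
zero energy, so it is the stationary one. Its linearized operator has index
zero. It is injective, by \eqref{eq:energy} applied to the monotone homotopy of
Hessians. The stationary cylinder is therefore regular, and the class of $x_0$
has nonzero image in $\HF^{kc+I}(H^{P^+})$. Since $H^{P^-}\le H\le H^{P^+}$, its
image in $\HF^{kc+I}(H)$ is nonzero too.

\textit{Step 5.} By Steps~3 and~4, the map $\HF^{kc+I}(H)\to\HF^{kc+I'}(H)$ has a
kernel. Hence $H$ has an orbit with action in
$[kc+\eta,kc+\eta+2e]\subset(kc,kc+\delta)$. If this orbit lies at level
$\rho_0$, its action is $kc+k\int_1^{\rho_0}\rho h''(\rho)\,d\rho$. The period of
the underlying Reeb orbit is $kA+k\int_1^{\rho_0}h''(\rho)\,d\rho$. Thus
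$\rho_0>1$, and the period lies in $(kA,kA+\delta)$.

Finally, suppose that all these Reeb orbits cover finitely many simple orbits,
with periods $A_1,\dots,A_q$. Consider the set of $k$ for which $(kA,kA+\delta)$
meets $A_i\Z$. For small $\delta$ it is empty if $A/A_i$ is rational. If $A/A_i$
is irrational, it has density $\delta/A_i$ by equidistribution. When
$\sum_i\delta/A_i<1$, these sets cannot contain all large $k$. This contradiction
completes the proof.\qed

\section{Symplectic homology of the symplectization}\label{sec:sh}

We return to the bundle $\pi:M\to B$. Until Section~\ref{subsec:ci} we assume
case (i) or (ii) of Theorem~\ref{thm:main}. For a generic compatible $J_B$, the
unparametrized simple spheres of Chern number $c_1$ form a manifold of dimension
$2n-6+2c_1$ \cite[Chapter~3]{MS12}. If $\kappa<0$ and $c_B\ge n-2$, this number
is negative, which justifies the last sentence of case (ii). In case (ii) we fix
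$J_B$ without nonconstant spheres. In case (i) we fix a generic $J_B$. The union
$Z\subset B$ of all nonconstant spheres is then covered by countably many smooth
maps from manifolds of dimension $2n-4$.

\subsection{Admissible Hamiltonians}

Write $W=(0,\infty)\times M$ with $\lambda=r\beta$. After changing its sign if
necessary, a supporting form is $\alpha=g\beta$ with $g>0$. Then
$\lambda=\rho\alpha$ for $\rho=r/g$.

We use only loops $x$ in $W$ with contractible projection to $B$. A disk $w$
bounding the projection trivializes $TW\cong\pi^*TB\oplus\C$ along $x$. Define
\[
 |x|=\mu(x;w)+2\kappa\Bigl(\int x^*\beta-\int w^*\omega\Bigr),
\]
and correct the mean index by the same term. Both are independent of $w$, and the
mean index remains homogeneous under iteration. The degrees are real numbers. By
Stokes' theorem, the usual index formula for curves of genus zero in $W$ holds
with these degrees.

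Let $\pi:E\to B$ be the Hermitian line bundle with unit circle bundle $M$.
Identify $W$ with $E\setminus B$ so that $r$ is the squared norm. Then $\lambda$
and the Reeb field $R_\beta$ extend smoothly to $E$. The connection, $J_B$, and
the complex structure of the fibers define an almost complex structure $J_0$ on
$E$. We use $d\lambda$-compatible structures $J$ on $W$ that equal $J_0$ near $B$
and are of contact type at infinity. The exact form $d\lambda$ is nonnegative on
complex lines in $E$ and positive on those in $W$. Hence every nonconstant
$J$-holomorphic sphere in $E$ lies in $B$.

Let $\sigma\notin\Z$, and let $T>0$ lie outside $\Spec(\alpha)$. A function
$H:E\to\R$ is \emph{admissible of type} $(\alpha;\sigma,T)$ if it is convex in
$r$ along every ray, equals $\sigma r$ near $B$, and equals $T\rho$ plus a
constant near infinity. We take $\sigma=-\frac14$ unless stated otherwise. The
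points of $B$ are constant orbits of action zero.

\emph{Every one-periodic orbit of $H$ in $W$ has positive action.} Indeed, its
action is the integral of $r\partial_rH-H\ge0$. At a zero of this function,
$H-\sigma r$ attains its minimum value $0$, so $X_H=\sigma R_\beta$ there. This
vector field has no one-periodic orbit in $W$.

We call a homotopy \emph{almost monotone} if
$\int\sup\max\{\partial_sH_s,0\}\,ds$ is smaller than the action of every output
orbit in $W$.

Gromov--Floer compactness in $E$ is applied with the symplectic form
$d(\varsigma(r)\beta)$, where $\varsigma(0)>0$, $\varsigma'>0$, and
$\varsigma(r)=r$ outside a small neighborhood of $B$. This form is compatible
with $J$ and exact on $W$. With respect to it, $X_H$ is generated by
$H+\sigma(\varsigma(r)-r)$. Solutions in $W$ with given ends therefore have
bounded energy.

\subsection{Compactness at the negative end}

The first lemma is a relative version of the dimension count of Hofer and
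Salamon \cite{HS95}.

\begin{lemma}\label{lem:cy}
Assume case \textup{(i)}. Consider Floer cylinders in $W$ for a nondegenerate
perturbation of an admissible Hamiltonian, for an almost monotone homotopy, or
for a one-parameter family of such homotopies. For generic data, the cylinders in
a moduli space of dimension at most one avoid a neighborhood of $B$.
\end{lemma}

\begin{proof}
Take a sequence $u_\nu$ of such cylinders, and pass to a Gromov--Floer limit in
$E$. By \eqref{eq:energy}, the actions of the loops $u_\nu(s,\cdot)$ are bounded
below by a positive constant. Hence no cylinder of the limit lies in $B$ or is
asymptotic to a point of $B$. The limit is a chain of cylinders in $E$ with ends
in $W$, together with bubbles in $B$.

Let $u$ be one of these cylinders. Near $B$, the projection $\pi u$ is
$J_B$-holomorphic and $u$ is a holomorphic section of $(\pi u)^*E$, with the
holomorphic structure twisted by the Hamiltonian term. So $u$ meets $B$ at
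finitely many points $\zeta_1,\dots,\zeta_l$, with multiplicities $d_i\ge1$.
Since $u_\nu$ avoids $B$, bubbling occurs at every $\zeta_i$, and hence
$u(\zeta_i)\in Z$. Conversely, bubbles can be attached only at these points.

Let $e(u)$ be the expected dimension of the moduli space of cylinders \emph{in
$W$} with the same ends and equation as $u$. We have
$TE\cong\pi^*TB\oplus\pi^*E$. The first summand has zero Chern number on spheres.
The second is trivialized over $W$ by the tautological section, which vanishes
along $B$. So the expected dimension at $u$ in $E$ is $e(u)+2\sum d_i$. Marking
the points $\zeta_i$ adds $2l$. Prescribing the multiplicities subtracts
$2\sum d_i$. The conditions $u(\zeta_i)\in Z$ subtract $4l$. The result is
\[
 e(u)-2l .
\]

These conditions are cut out transversely for generic $J$, although $J$ is fixed
near $B$. Indeed, $u$ has injective points outside that neighborhood
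\cite{FHS95}. Restrict the universal linearized operator to sections vanishing to
order $d_i$ at $\zeta_i$. An element of its cokernel solves the adjoint equation
away from the $\zeta_i$ and vanishes on an open set of injective points, so it is
zero by unique continuation. The evaluation maps and normal jets at the $\zeta_i$
are therefore submersive on the universal moduli space, as in
\cite[Section~6]{CM07}, and the Sard--Smale theorem applies.

Thus $e(u)\ge2l$ for every cylinder of the limit. The sum of the numbers $e(u)$
is at most one, so $l=0$ for each of them. The limit is disjoint from $B$.
\end{proof}

In case (ii) we also need planes and pairs of pants. Let $S$ be a sphere with one
output puncture and at most two input punctures. Consider Floer's equation on
$S$, with the usual form at infinity. Near $B$ we require it to be
$(du-R_\beta\otimes\tau)^{0,1}=0$, where $\tau$ is a one-form on $S$ equal to
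$\sigma_0\,dt$ on the output end and to $\sigma_i\,dt$ on the $i$th input end.

\begin{lemma}\label{lem:nosphere}
Assume case \textup{(ii)}, and suppose that
\begin{equation}\label{eq:ceil}
 \lceil\sigma_0\rceil\le\sum_{i\ge1}\lceil\sigma_i\rceil .
\end{equation}
Then the solutions $S\to W$ with given ends avoid a neighborhood of $B$. This
holds uniformly in compact families of data, and as two such surfaces are glued
along a long neck.
\end{lemma}

\begin{proof}
Suppose that $\inf r\circ u_\nu\to0$. As $E$ contains no spheres, the derivatives
of $u_\nu$ are uniformly bounded in $E$. By Hurwitz's theorem, a local limit of
the $u_\nu$, or of their translates along an end, either avoids $B$ or lies in
$B$. In the second case it extends to a $J_B$-holomorphic sphere, so it is
constant.

On an end with slope $\sigma$, put
$a_\nu(s)=\frac1{4\pi}\int\log r(u_\nu(s,t))\,dt$. If $a_\nu(s_\nu)\to-\infty$,
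then the loops $u_\nu(s_\nu,\cdot)$ subconverge in $C^1$ to a point of $B$.
Floer's equation then gives
\begin{equation}\label{eq:flux}
 a_\nu'(s_\nu)=\int\beta(\partial_tu_\nu)\,dt-\sigma=k_\nu-\sigma+o(1),
\end{equation}
where $k_\nu\in\Z$ is the winding number of the loop around $B$ in a local
trivialization. Since $\sigma\notin\Z$, there is a constant $C$ such that
$a_\nu'\ne0$ wherever $a_\nu<-C$. We may assume that the limit of $a_\nu$ at the
puncture exceeds $-C$. Then $a_\nu$ increases toward the puncture wherever
$a_\nu<-C$, since otherwise it would have a local minimum below $-C$.

Consequently, if $u_\nu$ approaches $B$ somewhere on an end, then
$a_\nu\to-\infty$ on the boundary circle of that end. In every case, a
subsequence of $u_\nu$ converges on compact subsets of $S$ to a point of $B$. The
winding numbers of the boundary circles of the ends then satisfy
$k_0=\sum_{i\ge1}k_i$. By \eqref{eq:flux} and the sign of $a'_\nu$, we have
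$k_0<\sigma_0$ and $k_i>\sigma_i$ for $i\ge1$. This contradicts \eqref{eq:ceil}.

The argument is unchanged for convergent sequences of data. On a long neck,
$a_\nu$ again has no critical point below $-C$. So one of the two pieces
converges to a point of $B$ with $a_\nu$ increasing outward at all of its ends,
and the same contradiction applies to that piece.
\end{proof}

Let $\HF(\alpha;\sigma,T)$ be the Floer homology in $W$ of an admissible
Hamiltonian of that type, and let $\HF(\alpha,T)=\HF(\alpha;-\frac14,T)$. In case
(i) we use only the latter groups.

\begin{proposition}\label{prop:package}
The groups $\HF(\alpha,T)$ are well defined and finite-dimensional, and they have
the following properties.
\begin{itemize}
\item[(a)] They form a direct system in $T$, whose limit $\SH$ is independent of
$\alpha$.
\item[(b)] Suppose that the closed orbits with contractible projection and period
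in $(T,T')$ are finitely many orbits $\gamma_1,\dots,\gamma_q$, $q\ge0$, all of
the same period. Then there is an exact sequence
\[
 \cdots\to\HF_j(\alpha,T)\to\HF_j(\alpha,T')\to\bigoplus_i\HF_j(\gamma_i)\to\cdots .
\]
\item[(c)] In case \textup{(ii)} there are products
$\HF(\alpha,T)\otimes\HF(\alpha,T')\to\HF(\alpha,T+T')$ of degree $-n-1$. They
induce a product on $\SH$ that is independent of $\alpha$.
\end{itemize}
\end{proposition}

\begin{proof}
The two lemmas and the maximum principle keep all relevant solutions in a compact
subset of the exact manifold $W$. The constructions for Liouville domains
\cite[Section~3]{Sei08}, \cite{Rit13} therefore apply, provided that the
homotopies in case (i) are almost monotone and that \eqref{eq:ceil} holds in case
(ii). The latter is clear when all slopes at $B$ equal $-\frac14$.

The Hamiltonians of one type form a convex set. Along a segment in this set, the
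actions of the orbits in $W$ have a positive lower bound. So the segment can be
cut into steps that are almost monotone in both directions, which gives
independence of $H$. Increasing $T$ uses monotone homotopies. For two contact
forms, every admissible Hamiltonian of one is dominated by an admissible
Hamiltonian of the other with much larger slope. The resulting monotone
continuation maps interleave the two systems; for the maximum principle in this
situation see \cite[Section~3e]{Sei08} or \cite{MU19}. This proves (a) and (c).

For (b), obtain a Hamiltonian of slope $T'$ by bending one of slope $T$ convexly
in the region where it is linear in $\rho$. Since $r\partial_rH-H$ increases
along rays, the new orbits have larger action than the old ones. The sequence is
that of the action filtration.
\end{proof}

\subsection{Morse--Bott calculation}

\begin{proposition}\label{prop:compute}
In case \textup{(i)}, $\SH_{n+1}$ is infinite-dimensional. In case
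\textup{(ii)}, there are nonzero classes $z_m\in\SH$, $m\ge1$, with
\begin{equation}\label{eq:classes}
 |z_m|=n+1+m\Delta,\qquad z_mz_{m'}=z_{m+m'},
\end{equation}
where $\Delta=2\kappa<0$.
\end{proposition}

\begin{proof}
Take $\alpha=\beta$ and an admissible $H=h(r)$ with $h''>0$ wherever $h'\in\Z$.
Its orbits in $W$ form Morse--Bott manifolds $M_m=\{h'=m\}\cong M$, one for each
integer $m\in(\sigma,T)$. Their actions increase with $m$. Fix a Morse--Smale
pair on $M$ whose function has a single local maximum. We compute with the
cascade complex \cite{Fra04,BO09,DL19}. The proofs of Lemmas~\ref{lem:cy}
and~\ref{lem:nosphere} apply to cascades without change. A critical point $y$ on
$M_m$ has degree $2\kappa m-n+\ind y$.

\textit{Step 1.} Assume case (i). There are no generators in degrees above $n+1$,
and the generators in degree $n+1$ are the maxima $y_m\in M_m$, $0\le m<T$. We
claim that they are cycles when $J$ is close to $J_0$.

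The Morse differential of $y_m$ is zero. Any other term of $\partial y_m$
involves a nonconstant Floer cylinder whose output lies in $Y\subset M_{m'}$ for
some $m'$. Here $Y$ is the closure of the union of the stable manifolds of the
critical points of index $2n$. It is compact and one-dimensional. After moving
the Morse--Smale pair by a generic diffeomorphism, we have
$\pi(Y)\cap Z=\emptyset$.

Suppose that such cylinders exist for a sequence $J_\nu\to J_0$. As in
Lemma~\ref{lem:cy}, their limit does not break along $B$. Its last nonconstant
cylinder is a $J_0$-Floer cylinder $u$ in $E$ from some $M_{m''}$, $m''>m'$, to a
point of $Y\subset M_{m'}$. Since $X_H$ is vertical, $\pi u$ extends to a
$J_B$-holomorphic sphere through a point of $\pi(Y)$. It is therefore a constant
outside $Z$. A limit of cylinders in $W$ can meet $B$ only at points of $Z$, so
$u$ lies in a single punctured fiber. This is impossible, because its ends have
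different winding numbers $m''$ and $m'$.

Thus $\dim\HF_{n+1}(\beta,T)=\lfloor T\rfloor+1$. The maps that increase $T$ are
injective in this degree, since the quotient complexes vanish in degree $n+2$.
Hence $\SH_{n+1}$ is infinite-dimensional.

\textit{Step 2.} Assume case (ii), and use $J_0$. All Floer and continuation
cylinders for functions of $r$ now lie in punctured fibers, so they preserve the
winding number. Hence $\HF(\beta;\sigma,T)$ is the direct sum of the groups
$H_*(M_m)$. For $T>m+\frac14$ and $m\ge0$, the continuation map
\begin{equation}\label{eq:inject}
 \HF(\beta;m-\tfrac14,m+\tfrac14)\longrightarrow\HF(\beta,T)
\end{equation}
is defined by Lemma~\ref{lem:nosphere}. Up to additive constants, we can use a
monotone homotopy that is constant near $M_m$. By \eqref{eq:energy} its cylinders
are stationary, so \eqref{eq:inject} is the inclusion of the summand $H_*(M_m)$.

Counting planes, which is allowed by \eqref{eq:ceil}, gives a class
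$\mathbf 1\in\HF_{n+1}(\beta,\frac14)$. Multiplication by $\mathbf 1$ is the
continuation map $\HF(\beta,\frac14)\to\HF(\beta,\frac12)$, by the usual gluing
argument \cite{Rit13}. Hence $\mathbf 1\ne0$, and $\mathbf 1\cdot\mathbf 1$ is
the image of $\mathbf 1$.

Rotating the fibers by $e^{2\pi imt}$ replaces $H$ by $H+mr$ and raises degrees
by $2\kappa m$. It carries $\mathbf 1$ to a nonzero class
$\mathbf 1_m\in\HF(\beta;m-\frac14,m+\frac14)$. On a pair of pants $S$ there is a
map $S\to S^1$ equal to $e^{2\pi imt}$, $e^{2\pi im't}$ and $e^{2\pi i(m+m')t}$
on the three ends. Rotating solutions by this map shows that
$\mathbf 1_m\cdot\mathbf 1_{m'}$ is the image of $\mathbf 1_{m+m'}$ in
$\HF(\beta;m+m'-\frac14,m+m'+\frac12)$. Products commute with continuation maps.
So the images $z_m\in\SH$ of the classes $\mathbf 1_m$ satisfy
\eqref{eq:classes}, and they are nonzero because \eqref{eq:inject} is injective.
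\end{proof}

\subsection{Complete intersections}\label{subsec:ci}

Assume case (iii). Then $n\ge2$ and $B$ is simply connected. By Bertini's
theorem, $B$ is a hyperplane section of a smooth complete intersection
$\overline X$ of the same multidegree. The affine variety
$X=\overline X\setminus B$ has trivial canonical bundle and gives a Liouville
filling of $(M,\xi)$. In this case we let $\HF(\alpha,T)$ and $\SH$ denote the
usual Floer groups and symplectic homology of this filling. For them, all parts
of Proposition~\ref{prop:package} are standard \cite{Sei08,Rit13,McL12}.

\begin{lemma}\label{lem:ci}
In case \textup{(iii)} there are nonzero classes $z_m\in\SH$ satisfying
\eqref{eq:classes} with $\Delta=2^{n+1}\kappa$.
\end{lemma}

\begin{proof}
We use the cohomological grading $\SH^j=\SH_{n+1-j}$. Ganatra and Pomerleano
\cite[Theorem~1.1]{GP20} construct, over any ground ring, a multiplicative
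spectral sequence converging to $\SH^*(X)$. Its first page is the logarithmic
cohomology ring, which for a smooth divisor is
\[
 H^*(X)\oplus\bigoplus_{v\ge1}H^*(M)\,t^v,\qquad \deg t=-2\kappa\ge2 .
\]
The differential $d_j$ raises the degree by one and lowers $v$ by $j$.

All terms with exponent greater than $v$ have degree greater than $\deg t^v$, so
$t^v$ is never a boundary. The terms with exponent $v-j$ have degree at most
$\deg t^v-2j+2n+1$, so $d_jt^v=0$ for $j>n$. Over $\Z_2$ every page is
commutative, so the square of any element of a page is a cycle on that page. By
induction, $t^{2^n}$ survives $d_1,\dots,d_n$, and hence all differentials. Let
$z\in\SH$ be a homogeneous lift of it. Then $z_m=z^m$ lifts $t^{2^nm}\ne0$.
\end{proof}

\section{Computation of linearized contact homology}\label{sec:lch}

In this section $\kappa>0$. Let $h_B$ be the positive generator of
$\omega(\pi_2(B))$, so that $\kappa=c_B/h_B$.

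\subsection{Chains of spheres}

Let $f$ be a Morse function on $B$, with gradient taken in the metric
$\omega(\cdot,J_B\cdot)$. A \emph{chain} from a critical point $x$ to a critical
point $y$ is a sequence $z_0,w_1,z_1,\dots,w_q,z_q$, $q\ge0$, of the following
kind. The $z_i$ are negative gradient segments, possibly constant or broken. The
first starts at $x$ and the last ends at $y$. Each $w_i$ is a nonconstant
$J_B$-holomorphic sphere through the end of $z_{i-1}$ and the start of $z_i$. The
\emph{weight} of the chain is $\sum_ic_1(w_i)$. The next lemma is a standard kind
of dimension count for monotone manifolds; cf.\ \cite{DL19}.

\begin{lemma}\label{lem:chains}
For generic $J_B$, a generic $f$ is Morse--Smale and has the following
properties.
\begin{enumerate}
\item If $c\ge1$ and there is a chain from $x$ to $y$ of weight at most $c$, then
$\ind x-\ind y+2c\ge2$.
\item The unstable manifolds of dimension at most one meet no holomorphic sphere
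of Chern number one.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a chain from $x$ to $y$ of least weight, and cut it at every critical point
on its gradient segments. Along a piece without spheres the Morse index does not
increase. It therefore suffices to prove (i) for a single piece containing a
sphere, with $c$ equal to its weight.

By minimality, the endpoints $x$ and $y$ of this piece are distinct. Its spheres
are simple, have distinct images, and have distinct entry and exit points. Its
gradient segments are pairwise disjoint. Indeed, if any of these statements
failed, we could delete a sphere or replace a cover by the underlying simple
sphere.

Group together the spheres that are joined by constant segments. We obtain $l\ge1$
simple stable maps with two marked points, of Chern numbers $c^1,\dots,c^l$. For
generic $J_B$ they vary in manifolds of dimension at most $2n+2c^i-2$
\cite[Theorem~6.2.6]{MS12}. Each of the $l-1$ intermediate segments imposes a
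condition of codimension $2n-1$. The first and last segments impose conditions of
codimension $2n-\ind x$ and $\ind y$.

These conditions are transverse for generic $f$. A variation of $f$ near an
interior point of a nonconstant segment moves its endpoint in any direction
transverse to the flow, and does not affect the other segments. If the first or
last segment is constant, we move the critical point instead. Hence
\[
 0\le\sum_{i=1}^l(2n+2c^i-2)-(l-1)(2n-1)-(2n-\ind x)-\ind y
 =2c+\ind x-\ind y-l-1 ,
\]
which proves (i). Spheres of Chern number one are simple and sweep out a set of
dimension at most $2n-2$. The same variations of $f$ give (ii) and the
Morse--Smale condition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:positive}(i)}

Choose $J_B$ and $f$ as in Lemma~\ref{lem:chains}, with $1\le f\le2$ and with
distinct critical values. Put $\beta_\epsilon=(1+\epsilon f)\beta$, and let
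$J_\epsilon$ be the cylindrical structure lifting $J_B$. Given an integer $N$,
for small $\epsilon$ the contractible orbits of action below $N+\frac12$ are the
$mh_B$-fold fibers over the critical points $x$, where $mh_B\le N$. The
corresponding generators $q_{x,m}$ of the contact algebra have degree
\begin{equation}\label{eq:degree}
 |q_{x,m}|=2mc_B-2+\ind x .
\end{equation}
We use two results from \cite{Xie26}.
\begin{itemize}
\item[(X1)] (Lemma~3.7 and Proposition~4.6.) For a sequence $N_j\to\infty$ there
are nondegenerate perturbations $\beta_j$ of $\beta_{\epsilon_j}$, where
$\epsilon_j$ and the perturbations may be taken as small as we wish. The
$q_{x,m}$ with $mh_B\le N_j$ freely generate a sub-DGA $A_j$ of the contractible
contact algebra of $\beta_j$. The differential of $q_{x,m}$ is the Morse
differential at level $m$ plus a polynomial in the $q_{y,m'}$ with $m'<m$.
Cobordism maps $f_j$ identify $A_j$ with the subalgebra of $A_{j+1}$ generated by
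the $q_{x,m}$ with $mh_B\le N_j$.
\item[(X2)] (Lemma~4.4 and Sections~4.3--4.4.) Suppose that the $A_j$ have graded
augmentations compatible with the $f_j$. Suppose also that the spectral sequences
of the linearized complexes, filtered by $m$, collapse at $E^1$. Then every
nondegenerate $\alpha$ has a graded augmentation satisfying \eqref{eq:lch}.
\end{itemize}
Although \eqref{eq:betti} is a standing assumption in \cite[Section~4]{Xie26}, it
is used there only to verify the two hypotheses of (X2). We verify them directly,
taking $N_1\ge h_B$.

\textit{Step 1.} We show that certain moduli spaces are empty. Fix $N$. Suppose
that, for a sequence $\epsilon\to0$, there are $J_\epsilon$-holomorphic buildings
of genus zero with positive end $q_{x,m}$ and negative ends $q_{y_i,m_i}$. Apply
Morse--Bott compactness \cite[Proposition~4.16]{Bou02} to their components, and
project the limit to $B$. We obtain a tree of $J_B$-holomorphic spheres joined by
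gradient segments. By Stokes' theorem its area is $(m-\sum_im_i)h_B$, so its
Chern number is $(m-\sum_im_i)c_B$.

Let $q_{y,m'}$ be a negative end with $m'<m$. The path in the tree from the
positive end to this end is a chain from $x$ to $y$ of weight at most
$(m-m')c_B$. Lemma~\ref{lem:chains}(i) and \eqref{eq:degree} give
\begin{equation}\label{eq:gap}
 |q_{x,m}|-|q_{y,m'}|\ge2 .
\end{equation}
Suppose instead that there is no negative end and that $|q_{x,m}|=1$. Then
$m=c_B=\ind x=1$. The tree contains exactly one nonconstant sphere, which has
Chern number one and meets the closure of the unstable manifold of $x$. This
contradicts Lemma~\ref{lem:chains}(ii).

Hence, for small $\epsilon$, the compactified moduli spaces violating
\eqref{eq:gap} are empty, and so are those of planes with a positive end of
degree one. By compactness they remain empty under small perturbations, as in the
proof of \cite[Lemma~3.6]{Xie26}. Their virtual counts vanish by
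\cite[Theorem~1.1(iv)]{Par19}. We choose each $\beta_j$ so that this holds with
$N=N_j$.

\textit{Step 2.} By Step~1 the differential of $A_1$ has no constant terms, so
sending all generators to zero is an augmentation. Given a graded augmentation of
$A_j$, transport it by $f_j$ and extend it by zero on the remaining generators of
$A_{j+1}$. These have $m\ge2$, hence degree at least two. Their differentials
have positive degree, so the extension is a graded augmentation.

The linearized differential has degree $-1$. By \eqref{eq:gap} it has no
component that lowers $m$. Each linearized complex is therefore a direct sum of
Morse complexes, and its spectral sequence collapses at $E^1$. Now (X2) gives
\eqref{eq:lch}.\qed

\section{Multiplicity of closed Reeb orbits}\label{sec:mult}

\subsection{Proof of Theorem~\ref{thm:main}}

Suppose that only finitely many simple orbits of $\alpha$ have a projection of
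finite order in $\pi_1(B)$. Let $\gamma_1,\dots,\gamma_q$ be their least iterates
with contractible projection, and let $A_i$ be the period of $\gamma_i$. The
closed orbits with contractible projection are exactly the $\gamma_i^k$. They are
isolated, and their periods form a discrete set. By Theorem~\ref{thm:sdm}, none
of them is an SDM. Hence (L3) gives
\begin{equation}\label{eq:strict}
 \HF_j(\gamma_i^k)\ne0\quad\Longrightarrow\quad
 j-n-1<k\hmu(\gamma_i)\le j+n+1 .
\end{equation}

Assume case (i). For $j=n+1$, \eqref{eq:strict} reads
$0<k\hmu(\gamma_i)\le2n+2$, which holds for only finitely many pairs $(i,k)$. Let
$T_0>0$ be smaller than all periods. Proposition~\ref{prop:package}(b) gives
\[
 \dim\SH_{n+1}\le\dim\HF_{n+1}(\alpha,T_0)
 +\sum_{i,k}\dim\HF_{n+1}(\gamma_i^k)<\infty .
\]
This contradicts Proposition~\ref{prop:compute}.

Assume case (ii) or (iii). Let $z_m$ and $\Delta<0$ be given by
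Proposition~\ref{prop:compute} or Lemma~\ref{lem:ci}. As in \cite{FP26}, we
consider the spectral invariants
\[
 s_m=\inf\{T: z_m\text{ lies in the image of }\HF(\alpha,T)\to\SH\}.
\]
By Proposition~\ref{prop:package}(c), $s_{m+m'}\le s_m+s_{m'}$. Hence
$\bar s=\lim s_m/m$ exists, and
\begin{equation}\label{eq:fekete}
 s_m\ge m\bar s\qquad(m\ge1).
\end{equation}

The group $\HF(\alpha,T_0)$ is finite-dimensional and $|z_m|\to-\infty$, so
$s_m\ge T_0$ for large $m$. For such $m$ and $T<s_m<T'$, the map
$\HF(\alpha,T)\to\HF(\alpha,T')$ is not surjective in degree $|z_m|$. By
Proposition~\ref{prop:package}(b) and \eqref{eq:strict}, there are $i$ and $k_m$
with
\[
 s_m=k_mA_i,\qquad m\Delta<k_m\hmu(\gamma_i)\le m\Delta+2n+2 .
\]
Pass to an infinite set of $m$ on which $i$ is constant. Then $\hmu(\gamma_i)<0$
and $k_m/m\to\Delta/\hmu(\gamma_i)$, so $\bar s=A_i\Delta/\hmu(\gamma_i)$.
Dividing the strict inequality by the negative number $\hmu(\gamma_i)$ gives
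$k_m<m\Delta/\hmu(\gamma_i)$. Thus $s_m<m\bar s$, contradicting
\eqref{eq:fekete}.

This proves the first assertion. If $\omega|_{\pi_2(B)}\ne0$, the homotopy
sequence of the bundle shows that the kernel of $\pi_1(M)\to\pi_1(B)$ is finite.
Each of the orbits found then has a contractible iterate, so
$r_\alpha=\infty$.\qed

\subsection{Proof of Theorem~\ref{thm:positive}(ii)}

The counting argument in \cite[Sections~5.1--5.2]{Xie26}, which follows
\cite{AbM26}, uses \eqref{eq:betti} in two places. The first is the homology
formula, which is now supplied by part (i).

The second is the last paragraph of the proof of \cite[Theorem~1.5]{Xie26}. There
$n$ is odd and $p=1$, and \eqref{eq:betti} is used only in the subcase
$2c_B\le n$. This subcase cannot occur. If it did, $n+1-2c_B$ would be an even
integer in $[0,2n]$, so $b_{n+1-2c_B}(B)>0$. Formula \eqref{eq:lch} would then
give $\LCH^0_1(M,\alpha;\varepsilon_\alpha)\ne0$, whereas no good contractible
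orbit has index $p=1$. The rest of both proofs applies unchanged.\qed

\end{document}
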